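\documentclass[]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}

\title{Subgroups of $\SL(3,\Z)$ with proper limit set are coherent and Howson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated Zariski-dense subgroup of $\SL(3,\Z)$ is virtually free, is virtually a closed surface group, or acts minimally on the flag variety. No regularity, hyperbolicity or finite presentability is assumed. Hence a Zariski-dense subgroup with proper limit set is coherent and Howson, and a positive answer to a question of Dey and Hurtado would imply that $\SL(3,\Z)$ is coherent. The key step shows that the limit set of a one-ended subgroup is connected. It rests on a recurrence argument for the limits of rank two of the subgroup.
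\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{Howson} if any two finitely generated subgroups have finitely generated intersection. It is \emph{coherent} if all its finitely generated subgroups are finitely presented. Both properties hold for $\SL(2,\Z)$, and both fail for $\SL(n,\Z)$ when $n\geq4$.

Ye and Zhang \cite{YZ} recently showed that $\SL(3,\Z)$ is not Howson, answering a question of Long and Reid \cite{LR}. Their example lies in the parabolic subgroup $\Z^2\rtimes\SL(2,\Z)$. Behind that question is the problem of determining the finitely generated subgroups of $\SL(3,\Z)$, posed by Kapovich \cite[Question 1.1]{Dur}. It includes Serre's question of whether $\SL(3,\Z)$ is coherent \cite[Problem F14]{Wall}. The difficulty lies in the Zariski-dense subgroups of infinite index. The standard examples are free groups and closed surface groups \cite{LRT}, and one wants to know whether there are others.

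Such a classification is known under strong dynamical hypotheses. Canary and Tsouvalas \cite{CT} proved that Anosov subgroups of $\SL(3,\R)$ are virtually free or surface groups, and Tsouvalas and Zhu \cite{TZ} extended this to relatively Anosov subgroups, using \cite{DT}. These groups come with a boundary map. They are also \emph{regular}: every projective limit of distinct elements has rank one.

We assume only that the limit set is not everything. Let $\F$ be the variety of flags in the real projective plane. A group acts \emph{minimally} on $\F$ if all its orbits are dense.

\begin{thm}\label{thm main}
Let $\Gamma\leq\SL(3,\Z)$ be a Zariski-dense subgroup which does not act minimally on $\F$. Then $\Gamma$ has a subgroup of finite index which is either locally free or the fundamental group of a closed hyperbolic surface. In particular, $\Gamma$ is coherent and Howson, and if it is finitely generated, then it is virtually free or virtually a surface group.
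\end{thm}

The hypothesis holds as soon as one point or one line of the projective plane has a non-dense orbit. Thus it holds whenever $\Gamma$ acts properly discontinuously on a nonempty open subset of the plane, of the dual plane, or of $\F$.

Dey and Hurtado \cite[Question 1.1]{DH} asked whether a finitely generated Zariski-dense discrete subgroup of a simple group of higher rank must be a lattice if it acts minimally on the flag variety. They showed that a positive answer would exclude $\Z^2*\Z$ from $\SL(3,\Z)$. By Theorem \ref{thm main}, it would settle the whole classification problem.

\begin{cor}\label{cor main}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every finitely generated subgroup of $\SL(3,\Z)$ which does not act minimally on $\F$ is finitely presented, and is even of type $F_\infty$.
\item Let $H,K\leq\SL(3,\Z)$ be finitely generated, with $H\cap K$ not finitely generated. Then $\langle H,K\rangle$ acts minimally on $\F$, or virtually preserves a line or a plane of $\Q^3$.
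\item Suppose that the question of Dey and Hurtado has a positive answer for subgroups of $\SL(3,\Z)$. Then $\SL(3,\Z)$ is coherent, and its finitely generated Zariski-dense subgroups of infinite index are virtually free or virtually surface groups.
\end{enumerate}
\end{cor}

We do not settle Serre's question: the case of minimal actions remains open.

Call an element of $\SL(3,\R)$ \emph{singular} if it is conjugate to $\diag(\lambda,\lambda,\lambda^{-2})$ with $|\lambda|\neq1$. There are no such elements in $\SL(3,\Z)$, because a repeated eigenvalue is rational and a unit. Most of the work for Theorem \ref{thm main} goes into the following result.

\begin{thm}\label{thm connected}
Let $\Gamma\leq\SL(3,\R)$ be a finitely generated Zariski-dense discrete subgroup without singular elements. If $\Gamma$ is one-ended, then its limit set in the projective plane is connected.
\end{thm}

For regular groups this is easy, since adjacent elements far out in the Cayley graph have nearby attracting points. In general the attracting point can jump along a line, and this happens near limits of rank two. We show that a disconnected limit set forces an infinite path of such jumps, and that a recurrent path of jumps fills the gap which it was supposed to create.

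Some ideas come from earlier work. The use of the absence of singular elements to enlarge a limit set is taken from \cite{DH}. The cuts in Section \ref{sec connected} are in the spirit of Stallings \cite{Sta} and Dunwoody \cite{Dun}, with a Noetherian ring in place of a finite presentation. The passage from a limit set which lifts to the sphere to an invariant convex cone is standard; compare \cite{Ben00,CT}.

\section{Limit sets: basic facts}

Let $\PP$ be the real projective plane and $\PP^*$ the plane of its lines. The lines of $\PP^*$ are the \emph{pencils}. The automorphism $g\mapsto(g^T)^{-1}$ preserves $\SL(3,\Z)$ and exchanges the actions on $\PP$ and $\PP^*$; we refer to this as \emph{duality}. The group $\SL(3,\R)$ also acts on the sphere $S^2$ of rays, which is the double cover of $\PP$. A \emph{segment} is a nondegenerate closed arc of a line.

We call $\gamma\in\SL(3,\R)$ \emph{loxodromic} if it has eigenvalues $\lambda_1>\lambda_2>\lambda_3>0$. For corresponding eigenvectors $e_1,e_2,e_3$, put
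\[
x_\gamma^+=[e_1],\qquad x_\gamma^-=[e_3],\qquad
\ell_\gamma^+=\PP\langle e_1,e_2\rangle,\qquad \ell_\gamma^-=\PP\langle e_2,e_3\rangle,
\]
and let $\varphi_\gamma$ be a linear form which defines $\ell_\gamma^-$.

From now on, $\Gamma$ denotes a Zariski-dense discrete subgroup of $\SL(3,\R)$.

\begin{defn}[Limit sets]
Let $\mathcal L\subset\F$ be the closure of the set of flags $(x_\gamma^+,\ell_\gamma^+)$, where $\gamma\in\Gamma$ is loxodromic. Its projections to $\PP$ and $\PP^*$ are denoted by $\Lambda=\Lambda_\Gamma$ and $\Lambda^*=\Lambda^*_\Gamma$. A \emph{limit map} of $\Gamma$ is a nonzero matrix of the form $\lim c_ng_n$, where $c_n\in\R$ and the $g_n\in\Gamma$ are distinct.
\end{defn}

We need the following standard facts.

\begin{enumerate}[label=\textbf{L\arabic*.}, leftmargin=2.4em]
\item \textbf{Minimality.}
The set $\mathcal L$ is nonempty and lies in every nonempty closed $\Gamma$-invariant subset of $\F$ \cite[\S3.6]{Ben97}. The same follows for $\Lambda$ in $\PP$ and for $\Lambda^*$ in $\PP^*$. Thus $\Gamma$ acts minimally on $\F$ if and only if $\mathcal L=\F$. The points $x_\gamma^-$ are dense in $\Lambda$, and the lines $\ell_\gamma^-$ are dense in $\Lambda^*$.

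\item \textbf{General position.}
No nonempty open subset of $\Lambda$ lies in a finite union of lines. Indeed, finitely many of its translates cover $\Lambda$, which is Zariski dense in $\PP$.

\item \textbf{Limit maps.}
A limit map $\pi$ is not invertible, by discreteness, and $\pi(\Lambda\setminus\ker\pi)\subset\Lambda$.

\item \textbf{Contraction to a line.}
Let $\sigma_1\geq\sigma_2\geq\sigma_3$ be the singular values, and suppose that $\sigma_2(g_n)/\sigma_3(g_n)\to\infty$. After passing to a subsequence, there are a point $\xi$ and a line $\ell$ such that $g_nC$ accumulates only on $\ell$, for every compact $C\subset\PP\setminus\{\xi\}$. For the powers of a loxodromic $\gamma$, we have $\xi=x_\gamma^-$ and $\ell=\ell_\gamma^+$.

\item \textbf{Continua.}
A \emph{continuum} is a nonempty compact connected metric space; see \cite{Nad}. Hausdorff limits of continua are continua. Every point of a nondegenerate continuum lies in arbitrarily small nondegenerate subcontinua. If a continuum is the union of two closed sets which meet in one point, then both sets are continua.
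\end{enumerate}

A continuum in $\PP$ is \emph{essential} if its preimage in $S^2$ is connected. In that case it meets every line. Otherwise the preimage consists of two disjoint continua $C$ and $-C$.

\begin{lem}\label{lem lines}
If $\Lambda$ contains a line and $\Lambda^*$ contains a pencil, then $\Gamma$ acts minimally on $\F$.
\end{lem}

\begin{proof}
The lines contained in $\Lambda$ form a nonempty closed invariant subset of $\PP^*$. This subset contains $\Lambda^*$, hence a pencil, and so $\Lambda=\PP$. By duality, $\Lambda^*=\PP^*$. Consider the set of lines $\ell$ such that $(y,\ell)\in\mathcal L$ for all $y\in\ell$. It is closed and invariant, so it suffices to show that it is nonempty.

Take a loxodromic $\gamma\in\Gamma$ and use its eigenbasis. If $\ell_\gamma^-$ is not in this set, then there is $y=[0:1:c]$ with $(y,\ell_\gamma^-)\notin\mathcal L$. For $t\in\R$, put $y_n=[t(\lambda_2/\lambda_1)^n:1:c]$ and choose flags $(y_n,\ell_n)\in\mathcal L$. Any limit of the $\ell_n$ contains $y$ and differs from $\ell_\gamma^-$, so it misses $x_\gamma^-$. Hence $\gamma^n(y_n,\ell_n)\to([t:1:0],\ell_\gamma^+)$, and $\ell_\gamma^+$ belongs to the set.
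\end{proof}

\begin{lem}[Dey--Hurtado {\cite[Theorem 5.1]{DH}}]\label{lem DH}
A Zariski-dense subgroup of $\SL(3,\Z)$ which contains a copy of $\Z^2$ acts minimally on $\F$.
\end{lem}

The subgroups which are not Zariski dense are well understood.

\begin{lem}\label{lem small}
Let $H\leq\SL(3,\Z)$ be a subgroup which is not Zariski dense. Then $H$ has a subgroup of finite index which preserves a line or a plane of $\Q^3$, or is abelian, or lies in a conjugate of $\SO(2,1)$. If $H$ is finitely generated and one-ended and contains no $\Z^2$, then the last case occurs.
\end{lem}

\begin{proof}
We may assume that $H$ is infinite with connected Zariski closure. Suppose that $H$ is irreducible over $\Q$. If it is not absolutely irreducible, then its commutant is a cubic field and $H$ is abelian. Otherwise its Zariski closure is a proper connected irreducible subgroup of $\SL(3,\mathbb C)$, hence the special orthogonal group of a quadratic form. This form is unique up to scale, so it can be taken real. It is indefinite because $H$ is infinite and discrete.

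For the last assertion, note that a finitely generated one-ended abelian group contains $\Z^2$. If $H$ preserves a rational line or plane, then it maps to $\GL(2,\Z)$ with kernel $T\leq\Z^2$. If $T=1$, then $H$ is virtually free. If $T\cong\Z$, then $H$ is virtually cyclic, or $H/T$ has an element of infinite order and $H$ contains $\Z^2$. So this case is also excluded.
\end{proof}

\section{Proof of Theorem \ref{thm main}}

In this section we use Theorem \ref{thm connected}. Its proof, in Section \ref{sec connected}, does not depend on anything below.

\subsection{Limit lines do not cross the limit set}

\begin{lem}\label{lem cross}
Suppose that $\Lambda$ contains no line.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\gamma\in\Gamma$ be loxodromic, and let $C\subset S^2$ be a continuum which projects into $\Lambda$. Suppose that $C$ contains no lift of $x_\gamma^-$, or that $C$ lies in a great circle. Then $\varphi_\gamma$ does not take both signs on $C$.
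\item If a line of $\Lambda^*$ passes through an interior point of a segment in $\Lambda$, then it contains that segment.
\item Every essential continuum contained in $\Lambda$ is equal to $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $\varphi_\gamma$ takes both signs. A Hausdorff limit of a subsequence of $\gamma^nC$ is then a continuum which projects into $\Lambda$ and contains both lifts of $x_\gamma^+$. Under either hypothesis it lies in a great circle, by L4 in the first case. So it contains half of that circle, and $\Lambda$ contains a line.

(b) Crossing the interior of a segment transversally is an open condition on a line. By (a), no line $\ell_\gamma^-$ does so, and these lines are dense in $\Lambda^*$.

(c) Such a continuum is not a line, so it does not lie in a line. Hence every $\varphi_\gamma$ takes both signs on its preimage. By (a), it contains every point $x_\gamma^-$.
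\end{proof}

\subsection{The convex case}

\begin{prop}\label{prop convex}
Suppose that $\Lambda$ contains no line. Let $H\leq\Gamma$ be finitely generated, torsion-free, one-ended and not virtually abelian. If $H$ preserves a nonempty properly convex open set $\Omega\subset\PP$, then $H$ is a closed hyperbolic surface group of finite index in $\Gamma$.
\end{prop}

\begin{proof}
The group $H$ preserves the Hilbert metric, so it acts freely and properly on $\Omega$. As $H$ is neither free nor virtually abelian, $\Omega/H$ is a closed surface of negative Euler characteristic. We may assume that it is orientable. By theorems of Kuiper and Benz\'ecri (see \cite[Theorem 3.2]{Gol} and \cite{Ben04}), $\partial\Omega$ is a strictly convex $C^1$ curve, every nontrivial $\gamma\in H$ is loxodromic, and the points $x_\gamma^+$ form a dense subset of $\partial\Omega$. The tangent line at $x_\gamma^+$ is $\gamma$-invariant and misses $x_\gamma^-$, so it is $\ell_\gamma^+$. Therefore $\partial\Omega\subset\Lambda$, and all tangent lines of $\partial\Omega$ belong to $\Lambda^*$. These lines cover $\PP\setminus\Omega$.

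Suppose that a line of $\Lambda^*$ meets $\Omega$. Then so does $\ell_\gamma^-$ for some loxodromic $\gamma\in\Gamma$. This line crosses $\partial\Omega$ at two points, one of which is not $x_\gamma^-$. A small arc of $\partial\Omega$ around that point contradicts Lemma \ref{lem cross}(a). We conclude that
\[
\Omega=\PP\setminus\bigcup_{\ell\in\Lambda^*}\ell .
\]
So $\Gamma$ preserves $\Omega$ and acts properly on it. Since $H$ acts cocompactly, it has finite index.
\end{proof}

\subsection{The essential case}

\begin{prop}\label{prop circle}
Suppose that $\Lambda$ is an essential continuum, and that some line meets $\Lambda$ in exactly one point. Then a subgroup of index at most two in $\Gamma$ is isomorphic to a Fuchsian group.
\end{prop}

\begin{proof}
Let $x_0$ be that point, and put $D=\Gamma x_0$. This is a countable dense subset of $\Lambda$. For each $x\in D$, choose a linear form $\psi_x$ whose kernel meets $\Lambda$ only in $x$.

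\emph{Step 1: a map to the circle.}
Let $\widetilde\Lambda\subset S^2$ be the preimage of $\Lambda$, let $e$ be a lift of $x_0$, and put
\[
K=\{y\in\widetilde\Lambda\mid\psi_{x_0}(y)\geq0\}.
\]
Then $\widetilde\Lambda=K\cup-K$ and $K\cap-K=\{\pm e\}$, and $\Lambda$ is obtained from $K$ by identifying $e$ with $-e$. The set $K$ is connected. Indeed, let $K=A\sqcup B$ with $A,B$ closed and nonempty and $e\in A$. If $-e\in A$, then $B$ is open and closed in $\widetilde\Lambda$. If $-e\in B$, then $A\cup-B$ and $B\cup-A$ disconnect $\widetilde\Lambda$.

Regard $D'=D\setminus\{x_0\}$ as a dense subset of $K$. For $x\in D'$, normalize $\psi_x(e)<0$. By L5, the sets
\[
A_x=K\cap\{\psi_x\leq0\},\qquad B_x=K\cap\{\psi_x\geq0\}
\]
are continua. They meet only in $x$, and they contain $e$ and $-e$ respectively. For distinct $x,y\in D'$, write $x<y$ if $\psi_x(y)>0$. In that case $A_x$ misses $y$, so $\psi_y<0$ on $A_x$. In the other case $B_x$ misses $y$, so $\psi_y>0$ on $B_x$ and $y<x$. It follows that $<$ is a linear order. For $x<y$, the set $B_x\cap A_y$ is a continuum, by L5 applied to $A_y$. Removing the two endpoints from any of $A_x$, $B_x$ and $B_x\cap A_y$ leaves a nonempty open subset of $K$, which meets $D'$. So the order is dense and has no least or greatest element, and we identify $D'$ with $\Q\cap(0,1)$.

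Define $q:K\to[0,1]$ by
\[
q(t)=\sup\{x\in D'\mid\psi_x(t)>0\}=\inf\{x\in D'\mid\psi_x(t)<0\},
\]
where the supremum and infimum are taken in $[0,1]$. The two formulas show that $q$ is lower and upper semicontinuous. Since $q(e)=0$ and $q(-e)=1$, it induces a continuous map $q:\Lambda\to\R/\Z$ which identifies $D$ with $\Q/\Z$. By construction, it has the following property.

\begin{itemize}
\item[$(*)$] Let $I,J$ be the two closed arcs bounded by distinct points $x,y\in D$. Then $\Lambda$ is the union of two continua $\Lambda_I,\Lambda_J$ with $\Lambda_I\cap\Lambda_J=\{x,y\}$, $q(\Lambda_I)=I$ and $q(\Lambda_J)=J$.
\end{itemize}

In particular, a connected subset of $\Lambda\setminus\{x,y\}$ lies in $\Lambda_I$ or in $\Lambda_J$. Hence two further points of $D$ lie in the same arc if and only if some subcontinuum of $\Lambda\setminus\{x,y\}$ contains both. This condition is $\Gamma$-invariant. So every element of $\Gamma$ preserves or reverses the cyclic order of $D$, and extends to a homeomorphism of $\R/\Z$. By density, $q$ is equivariant.

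\emph{Step 2: $q$ is constant on every continuum $C\subset\Lambda$ which lies in a line.}
Otherwise $q(C)$ contains an open arc $I$. By $(*)$, the set $C$ cannot miss two points of $D\cap I$. After shrinking $I$, it contains $D\cap I$. But $D\cap I$ is dense in the open set $q^{-1}(I)$, and this contradicts L2.

\emph{Step 3: the convergence property.}
Let $g_n\in\Gamma$ be distinct. After passing to a subsequence, and possibly to the inverses, we have $\sigma_2(g_n)/\sigma_3(g_n)\to\infty$. Take $\xi$ and $\ell$ as in L4. Let $b=q(\xi)$ if $\xi\in\Lambda$, and let $b$ be any point of the circle otherwise. Let $I$ be a closed arc with endpoints in $D$ which misses $b$. Then $\xi\notin\Lambda_I$, so every Hausdorff limit of the sets $g_n\Lambda_I$ is a continuum in $\Lambda\cap\ell$. By Step 2, the diameter of $g_nI$ tends to zero. Thus a subsequence of $g_n$ converges to a constant $a$, locally uniformly away from $b$. The inverses then converge to $b$, locally uniformly away from $a$.

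So $\Gamma$ acts on the circle as a convergence group. The kernel is finite and normal, hence trivial by Zariski density. By the convergence group theorem \cite{Tuk,Gab,CJ}, the orientation-preserving subgroup is conjugate to a Fuchsian group.
\end{proof}

\subsection{The classification}

The next result does not require $\Gamma$ to consist of integer matrices.

\begin{prop}\label{prop one ended}
Suppose that $\Gamma$ does not act minimally on $\F$. Let $H\leq\Gamma$ be a finitely generated, torsion-free, one-ended, Zariski-dense subgroup without singular elements. Then $H$ has finite index in $\Gamma$ and is virtually a closed hyperbolic surface group.
\end{prop}

\begin{proof}
By Lemma \ref{lem lines} and duality, we may assume that $\Lambda$ contains no line. By Theorem \ref{thm connected} and its dual, $\Lambda_H\subset\Lambda$ and $\Lambda_H^*\subset\Lambda^*$ are continua.

Suppose that $\Lambda_H$ is not essential. Let $C$ be one component of its preimage in $S^2$, and let $H'$ be the subgroup of index at most two which preserves $C$. Take a loxodromic $\gamma\in H'$. If $\varphi_\gamma$ took both signs on $C$, then $C$ would contain both lifts of $x_\gamma^+$. So $C$ lies in a closed half-space, and it generates an $H'$-invariant closed convex cone different from $\R^3$. As $H'$ is irreducible, this cone has nonempty interior and contains no nonzero subspace. Now Proposition \ref{prop convex} applies to $H'$. If $\Lambda_H^*$ is not essential, we obtain such a cone in the dual space, and use its dual cone.

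Suppose now that $\Lambda_H$ and $\Lambda_H^*$ are both essential. By Lemma \ref{lem cross}(c), we have $\Lambda=\Lambda_H$. There are two cases.

\emph{Case 1: $\Lambda$ contains no segment.}
Let $\gamma\in\Gamma$ be loxodromic. We claim that $\Lambda\cap\ell_\gamma^-=\{x_\gamma^-\}$. Any other point of the intersection lies in a nondegenerate continuum $C\subset\Lambda\setminus\{x_\gamma^-\}$, and $C$ is not contained in $\ell_\gamma^-$. A Hausdorff limit of a subsequence of $\gamma^nC$ is then a continuum in $\Lambda\cap\ell_\gamma^+$ which contains $[e_1]$ and $[e_2]$. It contains a segment, which is a contradiction. So Proposition \ref{prop circle} applies.

\emph{Case 2: $\Lambda$ contains a segment.}
Let $m$ be its line and $c$ an interior point. By Lemma \ref{lem cross}(b), the pencil at $c$ contains no element of $\Lambda^*$ other than $m$. It follows that $\Lambda^*$ contains no pencil. Otherwise, by invariance, it would contain the pencil at some point $z\notin m$, and hence the line through $z$ and $c$. The dual of Lemma \ref{lem cross}(c) now gives $\Lambda^*=\Lambda_H^*$. This essential continuum meets the pencil at $c$ in exactly one point, so the dual of Proposition \ref{prop circle} applies.

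In both cases $\Gamma$ is virtually Fuchsian. A finitely generated one-ended Fuchsian group is cocompact, and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
As before, we may assume that $\Lambda$ contains no line. Let $\Gamma_0\leq\Gamma$ be torsion-free of finite index, and suppose that it is not locally free. By Grushko's theorem and Stallings' theorem \cite{Sta}, it contains a finitely generated one-ended subgroup $H$. If $H$ is Zariski dense, apply Proposition \ref{prop one ended}. If not, then Lemmas \ref{lem DH} and \ref{lem small} show that $H$ contains no $\Z^2$ and virtually preserves the interior of a conic, so Proposition \ref{prop convex} applies. Either way, $\Gamma$ is virtually a closed hyperbolic surface group.

Finally, virtually free groups and virtual surface groups are coherent and Howson, and both properties can be checked on finitely generated subgroups.
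\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
Consider a finitely generated subgroup which does not act minimally. By Theorem \ref{thm main} and Lemma \ref{lem small}, it is virtually free, virtually a surface group or virtually abelian, or it virtually preserves a rational line or plane. In the first three cases it is Howson and of type $F_\infty$. In the last case it is virtually an extension of a finitely generated subgroup of $\GL(2,\Z)$ by a subgroup of $\Z^2$, so it is again of type $F_\infty$. This proves (1) and (2). Subgroups of finite index in $\SL(3,\Z)$ are finitely presented, so (3) follows.
\end{proof}

\section{Proof of Theorem \ref{thm connected}}\label{sec connected}

Let $\Gamma$ be as in Theorem \ref{thm connected}. Suppose for a contradiction that $\Lambda=\Lambda_0\sqcup\Lambda_1$, where both sets are closed and nonempty. Let $\chi:\Lambda\to\{0,1\}$ take the value $i$ on $\Lambda_i$. Fix $\kappa>0$ such that the distance from $\Lambda_0$ to $\Lambda_1$ exceeds $2\kappa$.

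We say that a limit map $\pi$ \emph{splits} if $\chi\circ\pi$ takes both values on $\Lambda\setminus\ker\pi$. Such a map has rank exactly two, and each value is taken on a nonempty open subset of $\Lambda$.

\subsection{Finite cuts}

Fix a finite generating set $S$ of $\Gamma$. The Cayley graph has an edge $(g,s)$ from $g$ to $gs$ for all $g\in\Gamma$ and $s\in S$. A \emph{cochain} is an integer-valued function on the edges. The following lemma replaces finite presentability.

\begin{lem}\label{lem finite}
There is $R$ such that every finitely supported cochain which vanishes on all closed paths of length at most $R$ is the coboundary of a finitely supported function on $\Gamma$.
\end{lem}

\begin{proof}
The group $\Gamma$ embeds in $G=\SL(3,\Z_p)$ for some prime $p$. This is clear for subgroups of $\SL(3,\Z)$, and follows from Cassels' embedding theorem \cite{Cas} in general. The completed group algebra $\mathcal A=\Z_p[[G]]$ contains $\Z\Gamma$, and it is left Noetherian by Lazard's theorem \cite[V.2.2.4]{Laz}.

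Identify the $1$-chains of the Cayley graph with $(\Z\Gamma)^S\subset\mathcal A^S$. The left $\mathcal A$-module spanned by the closed paths is spanned by finitely many of them, say $r_1,\dots,r_m$. Let $R$ bound their lengths. Given a cochain $c$ as in the statement, define a left $\mathcal A$-linear map
\[
T:\mathcal A^S\to\mathcal A,\qquad T(z)=\sum_{s\in S}z_s\sum_{h\in\Gamma}c(h,s)h^{-1}.
\]
For $z\in(\Z\Gamma)^S$, the coefficient of $g$ in $T(z)$ is $c(g^{-1}z)$. Hence $T(r_i)=0$ for all $i$. So $T$, and therefore $c$, vanishes on every closed path. Thus $c=du$ for some function $u$. Since $c$ has finite support and $\Gamma$ has one end, $u$ is constant outside a finite set. Subtract this constant.
\end{proof}

\subsection{A recurrent path of splitting maps}

By L2, there is a set $F$ of five points of $\Lambda$, no three of them collinear. For $g\in\Gamma$, let $f(g)$ be the value which $\chi$ takes on at least three points of $gF$. Call an edge \emph{cut} if $df$ is nonzero on it, and let $X\subset\Gamma$ be the set of initial vertices of cut edges. Let $\mathcal K$ be the set of limits of $g_n/\|g_n\|$, where the $g_n\in X$ are distinct. This set is compact.

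\begin{lem}\label{lem path}
Every element of $\mathcal K$ splits. Moreover, there is an infinite sequence of distinct elements $g_n\in X$ such that each $g_n^{-1}g_{n+1}$ has word length at most $R$.
\end{lem}

\begin{proof}
Let $\pi=\lim g_n/\|g_n\|\in\mathcal K$. After passing to a subsequence, there are $s\in S$ and $i\in\{0,1\}$ such that every $g_n$ maps the same three points of $F$ into $\Lambda_i$, and the same three points of $sF$ into $\Lambda_{1-i}$. At least one point of each triple lies outside $\ker\pi$. So $\pi$ splits.

For $i=0,1$, choose a loxodromic $\gamma_i\in\Gamma$ with $x_{\gamma_i}^+\in\Lambda_i$. Let $\rho_i$ be the unbounded path obtained by reading a word for $\gamma_i$ repeatedly. Every limit map of its vertices has rank one and image $x_{\gamma_i}^+$, and its kernel contains at most two points of $F$. So, after discarding an initial part, we have $f=i$ along $\rho_i$. In particular, $\rho_i$ has no cut edge.

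Generate an equivalence relation on the cut edges by relating two of them when they lie on a common closed path of length at most $R$. The restriction of $df$ to one class vanishes on all such paths. Suppose that every class is finite. By Lemma \ref{lem finite}, the restriction to the $j$th class is $du_j$, with $u_j$ finitely supported. The function $u_j$ is constant along $\rho_0$ and along $\rho_1$, so it vanishes on both. A path $\alpha$ from $\rho_0$ to $\rho_1$ then gives
\[
1=df(\alpha)=\sum_jdu_j(\alpha)=0.
\]
Therefore some class is infinite. Apply K\"onig's lemma to the initial vertices of its edges.
\end{proof}

\begin{lem}\label{lem recurrent}
There are $\pi\in\mathcal K$ and distinct elements $h_0=1,h_1,h_2,\dots$ of $\Gamma$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item each $h_n^{-1}h_{n+1}$ has word length at most $R$;
\item each $\pi_n=\pi h_n/\|\pi h_n\|$ belongs to $\mathcal K$;
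\item for every $\varepsilon>0$, the set $\{n\mid\|\pi_n-\pi\|<\varepsilon\}$ is infinite and has bounded gaps.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the ball of radius $R$ in $\Gamma$. Let $Y$ be the set of points $(\pi,s_1,s_2,\dots)\in\mathcal K\times B^{\mathbb N}$ for which the products $h_n=s_1\cdots s_n$, $n\geq0$, are distinct and satisfy (b). This set is compact. It is nonempty, because it contains every accumulation point of
\[
\bigl(g_m/\|g_m\|,\ g_m^{-1}g_{m+1},\ g_{m+1}^{-1}g_{m+2},\ \dots\bigr),
\]
where $(g_m)$ is the sequence of Lemma \ref{lem path}. The continuous map
\[
(\pi,s_1,s_2,\dots)\longmapsto(\pi s_1/\|\pi s_1\|,s_2,s_3,\dots)
\]
sends $Y$ into itself. By Birkhoff's theorem it has a uniformly recurrent point, and this gives (c).
\end{proof}

\subsection{No idempotent limits}

This is the only place where we use the absence of singular elements.

\begin{lem}\label{lem idempotent}
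If a limit map $\pi$ splits, then there is no limit map $p$ with $\pi p=\pi$.
\end{lem}

\begin{proof}
Suppose that $p=\lim c_kg_k$ is such a map. Since $p$ is not invertible, $\ker p=\ker\pi$. The image of $p-I$ lies in this kernel, so $p^2=p$. Choose coordinates in which $p=\diag(1,1,0)$. For large $k$, we can write
\[
c_kg_k=b_k\begin{pmatrix}A_k&0\\0&\mu_k\end{pmatrix}b_k^{-1},
\qquad b_k\to I,\quad A_k\to I_2,\quad \mu_k\to0 .
\]
The matrix $A_k$ is not scalar, because $g_k$ is not singular.

By L2, there are $x_1,\dots,x_4\in\Lambda\setminus\ker\pi$ with distinct images under $\pi$, such that $\pi x_1,\pi x_2\in\Lambda_0$ and $\pi x_3,\pi x_4\in\Lambda_1$. Write $b_k^{-1}x_i=[u_i:z_i]$ with $u_i\in\R^2$ a unit vector. For large $k$, the numbers $z_i$ are bounded and the four points $[u_i]$ are distinct. For $j\geq0$, we have
\[
g_k^jx_i=b_k[A_k^ju_i:\mu_k^jz_i],\qquad |\mu_k^jz_i|\leq|z_i|\,|A_k^ju_i|.
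\]
So the point $\pi g_k^jx_i\in\Lambda$ is at distance $o(1)$ from $\pi[A_k^ju_i:0]$ as $k\to\infty$, uniformly in $j$. Since $A_k\to I_2$, consecutive points of this sequence are at distance $o(1)$. Hence, for large $k$,
\begin{equation}\label{eq colour}
\chi(\pi g_k^jx_i)=\chi(\pi x_i)\qquad\text{for all }j\geq0 .
\end{equation}

Consider the action of $A_k$ on the projective line. If its eigenvalues are not real, then it is conjugate to a nontrivial rotation and moves each point by $o(1)$. So each forward orbit is $o(1)$-dense. If its eigenvalues are real, then they are positive. As $A_k$ is not scalar, the forward orbits of all points but at most one then have the same limit. In both cases, the orbit of $[u_1]$ or $[u_2]$ comes within $o(1)$ of the orbit of $[u_3]$ or $[u_4]$. By \eqref{eq colour}, the distance from $\Lambda_0$ to $\Lambda_1$ is zero, a contradiction.
\end{proof}

\subsection{The path is dominated by shearing}

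Fix $\pi$, $h_n$ and $\pi_n$ as in Lemma \ref{lem recurrent}, and put $\hat h_n=h_n/\|\pi h_n\|$. Thus $\pi\hat h_n=\pi_n$, and all the $\pi_n$ have the same image $E$. Let $v$ be a unit vector in $\ker\pi$. Choose unit vectors $v_n\in\ker\pi_n$ such that $\hat h_nv_n=\tau_nv$ with $\tau_n>0$. There is a unique linear form $\beta_n$ on $E$ such that
\begin{equation}\label{eq shear}
\langle\hat h_ny,v\rangle=\beta_n(\pi_ny)+\tau_n\langle y,v_n\rangle
\qquad\text{for all }y\in\R^3 .
\end{equation}
The number $\tau_n$ measures stretching along the kernel, and $\beta_n$ measures shearing towards it.

Since $\mathcal K$ is a compact set of matrices of rank two, the maps $\pi_n:v_n^\perp\to E$ have uniformly bounded inverses. We have $\hat h_{n+1}=\hat h_nt_n$ and $\pi_{n+1}=\pi_nt_n$ for a bounded sequence of matrices $t_n$. So \eqref{eq shear} gives
\[
(\beta_{n+1}-\beta_n)(\pi_{n+1}y)+\tau_{n+1}\langle y,v_{n+1}\rangle=\tau_n\langle t_ny,v_n\rangle .
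\]
Taking $y\in v_{n+1}^\perp$, we find a constant $C$ such that
\begin{equation}\label{eq step}
|\beta_{n+1}-\beta_n|\leq C\tau_n\qquad\text{for all }n.
\end{equation}

\begin{lem}\label{lem shear}
Put $M_n=\max_{m\leq n}|\beta_m|$. Then $M_n\to\infty$ and $\max_{m\leq n}\tau_m=o(M_n)$.
\end{lem}

\begin{proof}
First, $\tau_n+|\beta_n|$ is unbounded. Otherwise the matrices $\hat h_n$ are bounded. Along a subsequence we then have $\pi_n\to\pi$ and $\hat h_n\to p$ with $\pi p=\pi$, contrary to Lemma \ref{lem idempotent}.

Next, suppose that $\tau_n\to\infty$ and $|\beta_n|=O(\tau_n)$ along some subsequence. We may assume that $\pi_n\to\pi'\in\mathcal K$ along it. Choose indices $i=i(k)$ and $j=j(k)$ in this subsequence, tending to infinity, such that $\tau_i/\tau_j\to0$. Put $p_k=\hat h_j^{-1}\hat h_i$. By \eqref{eq shear},
\[
\pi_jp_k=\pi_i,\qquad
\tau_j\langle p_ky,v_j\rangle=(\beta_i-\beta_j)(\pi_iy)+\tau_i\langle y,v_i\rangle .
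\]
So the $p_k$ are bounded, and a limit $p$ of a subsequence satisfies $\pi'p=\pi'$. It is not invertible, because $p_kv_i=(\tau_i/\tau_j)v_j\to0$. Hence the elements $h_j^{-1}h_i$ take infinitely many values along this subsequence, and $p$ is a limit map. This again contradicts Lemma \ref{lem idempotent}.

Consequently, for every $\eta>0$ there is $T$ such that $\tau_m\leq\max(T,\eta|\beta_m|)$ for all $m$. Together with the first paragraph, this gives both assertions.
\end{proof}

\subsection{The limit set is connected}

We now use the shearing to move points of $\Lambda_0$ and of $\Lambda_1$, by small steps inside $\Lambda$, towards one and the same point.

\begin{proof}[Proof of Theorem \ref{thm connected}]
Choose $g_k\in\Gamma$ such that $\hat g_k=g_k/\|g_k\|\to\pi$. Write $\hat g_kv=\delta_kw_k$ with $\delta_k>0$ and $|w_k|=1$. Then $\delta_k\to0$, and we may assume that $w_k\to w$. By L2, there are unit vectors $x_1,\dots,x_4$, representing points of $\Lambda$, such that
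\[
[\pi x_1],[\pi x_2]\in\Lambda_0,\qquad[\pi x_3],[\pi x_4]\in\Lambda_1,
\]
and no two of $\pi x_1,\dots,\pi x_4,w$ are proportional. There is then $c>0$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $|\pi x_i+tw|\geq c$ for all $i$ and all $t\in\R$;
\item every linear form $\beta$ on $E$ satisfies $|\beta(\pi x_i)|\geq c|\beta|$ for some $i\in\{1,2\}$, and also for some $i\in\{3,4\}$.
\end{enumerate}
Choose $L$ so large that $[\pi x_i+tw]$ is within $\kappa/2$ of $[w]$ whenever $|t|\geq cL/2$. By (i), we can then choose $\varepsilon>0$ so small that adding a vector of norm at most $(L+2)\varepsilon$ to any $\pi x_i+tw$ moves its projective class by less than $\kappa/4$.

Let $N(k)$ be the least $n$ with $\delta_k|\beta_n|\geq L$. Then $N(k)\to\infty$. By \eqref{eq step} and Lemma \ref{lem shear}, we have $M_{N(k)}\leq L/\delta_k+o(M_{N(k)})$. Hence, as $k\to\infty$,
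\begin{equation}\label{eq small}
\delta_k|\beta_{N(k)}|=\delta_kM_{N(k)}\to L,\qquad
\max_{n\leq N(k)}\delta_k\tau_n\to0,\qquad
\max_{n\leq N(k)}\delta_k|\beta_{n+1}-\beta_n|\to0 .
\end{equation}
Write $\hat h_nx_i=y+\langle\hat h_nx_i,v\rangle v$ with $y\perp v$. Since $\pi y=\pi_nx_i$, the vector $y$ is bounded independently of $n$. So \eqref{eq shear} and \eqref{eq small} give
\[
\hat g_k\hat h_nx_i=\pi_nx_i+\delta_k\beta_n(\pi_nx_i)\,w+o(1),
\]
uniformly for $n\leq N(k)$.

Let $0=n_0<n_1<\dots<n_r$ be the indices $n\leq N(k)$ with $\|\pi_n-\pi\|<\varepsilon$. For these indices and for large $k$, we have
\begin{equation}\label{eq chain}
\bigl|\hat g_k\hat h_nx_i-\bigl(\pi x_i+\delta_k\beta_n(\pi x_i)\,w\bigr)\bigr|\leq(L+2)\varepsilon .
\end{equation}
By Lemma \ref{lem recurrent}(c), the differences $n_{j+1}-n_j$ and $N(k)-n_r$ are bounded independently of $k$. So \eqref{eq small} shows that $\delta_k|\beta_{n_{j+1}}-\beta_{n_j}|\to0$ uniformly in $j$, and that $\delta_k|\beta_{n_r}|\to L$.

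Fix a large $k$. By (i) and \eqref{eq chain}, consecutive points of the sequence
\[
[g_kh_{n_0}x_i],\ [g_kh_{n_1}x_i],\ \dots,\ [g_kh_{n_r}x_i]
\]
are less than $\kappa$ apart. All these points lie in $\Lambda$, and the first is within $\kappa$ of $[\pi x_i]$. Hence they all lie in $\Lambda_0$ if $i\in\{1,2\}$, and they all lie in $\Lambda_1$ if $i\in\{3,4\}$. By (ii) and the choice of $L$, the last point is within $\kappa$ of $[w]$ for some $i\in\{1,2\}$, and also for some $i\in\{3,4\}$. So the distance from $\Lambda_0$ to $\Lambda_1$ is at most $2\kappa$. This contradiction shows that $\Lambda$ is connected.
\end{proof}

\end{document}
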